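\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\shom}{\operatorname{\mathcal{H}\mathit{om}}}
\newcommand{\rdown}[1]{\lfloor{#1}\rfloor}
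\newcommand{\rup}[1]{\lceil{#1}\rceil}
\newcommand{\simq}{\sim_{\q}}

\begin{document}

\title[Effective Kawamata--Viehweg vanishing]
{An effective Kawamata--Viehweg vanishing theorem\\
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

In characteristic 0, Koll\'ar \cite{k-loc} used vanishing theorems of
Kawamata--Viehweg type to bound the depth of divisorial sheaves and to
control the Hilbert functions of stable families. Patakfalvi and Schwede
\cite{ps} proved analogous {\em local} results for $F$-singularities in
characteristic $p$. The {\em global} vanishing theorem is false there,
even for smooth surfaces \cite{ray} and for smooth Fano varieties
\cite{tot}.

We show that, for $F$-pure pairs, the failure is confined to a range that
depends only on the dimension. Vanishing holds for every divisor of the
form $K_X+\Delta+cH+(\mbox{nef})$, where $H$ is an ample Cartier divisor
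such that $H-(K_X+\Delta)$ is nef and $c$ is an explicit function of
$\dim X$. The constant is independent of the characteristic, of the
singularities, of the coefficients of $\Delta$ and of the degree of $H$.

Serre's theorem, in the form due to Fujita \cite{fuj}, gives such a $c$
depending on the variety and on the sheaves involved. Effective results are
known for surfaces \cite{eke, dcf, wit}. In higher dimensions there are
vanishing theorems under global assumptions: a Frobenius splitting
\cite{mr}, a lifting modulo $p^2$ \cite{di} or, for threefolds in large
characteristic, being of Fano type \cite{jiang}. If $H$ is already base
point free, effective generation of adjoint bundles is proved in
\cite{smi, kee, sch-can}. The theorems below do not say what happens inside
the bounded range. In particular, they do not answer the question of
\cite[Sec.6]{tot}, whether klt singularities of a given dimension are
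Cohen--Macaulay for all large $p$.

Schemes are separated and of finite type over an algebraically closed field
$k$ of characteristic $p>0$, unless stated otherwise. The absolute Frobenius
is denoted by $F$, and $q$ always stands for $p^e$.

\begin{defn}\label{pair.defn}
A {\it pair} $(X,\Delta)$ of dimension $n\geq 1$ consists of a reduced,
$S_2$ scheme $X$ of pure dimension $n$ with at worst nodes in codimension 1,
and an effective $\q$-divisor $\Delta$ such that $K_X+\Delta$ is
$\q$-Cartier. We only use divisors with no irreducible component in
$\sing X$. Set
$$
\Delta_e:=\rup{q\Delta}-\red\Delta,
$$
where $\red\Delta$ is the reduced divisor with the same support as $\Delta$.
Note that
$$
\rdown{(q-1)\Delta}\leq \Delta_e\qtq{and} p\Delta_e\leq \Delta_{e+1}.
\eqno{(\ref{pair.defn}.1)}
$$
The pair is {\it $F$-pure} at a point $x$ if $\o_X\to F^e_*\o_X(\Delta_e)$
splits at $x$ for every $e$. One gets the same notion using
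$\rdown{(q-1)\Delta}$ as in \cite{hw}, since
$p^j\Delta_e\leq\rdown{(p^{e+j}-1)\Delta}$ for $j\gg 1$.
\end{defn}

These are the characteristic $p$ counterparts of semi log canonical pairs.
They include smooth varieties with a simple normal crossing boundary, as
well as all strongly $F$-regular and all sharply $F$-pure pairs. Set
$$
c(n):=(n+3)^{4(n+1)^2}.
$$

\begin{thm}\label{main.thm}
Let $(X,\Delta)$ be an $F$-pure pair of dimension $n$, $f:X\to T$ a
projective morphism and $H$ an $f$-ample Cartier divisor such that
$H-(K_X+\Delta)$ is $f$-nef. Let $D$ be a $\z$-divisor such that
$$
D\simq K_X+\Delta'+A,
$$
where $0\leq \Delta'\leq \Delta$, $A$ is $\q$-Cartier and $A-c(n)H$ is
$f$-nef. Then
\begin{enumerate}
\item $R^if_*\o_X(D)=0$ for $i>0$,
\item $\o_X(D)$ is $f$-generated and
\item if $D$ is Cartier then it is $f$-very ample, locally on $T$.
\end{enumerate}
\end{thm}

If $H$ is base point free, the constant can be taken to be quadratic in $n$;
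see (\ref{special.say}). For arbitrary singularities, only the cohomologies
of low degree are lost.

\begin{thm}\label{general.thm}
In Theorem \ref{main.thm}, assume only that $(X,\Delta)$ is $F$-pure outside
a closed subset $Z\subset X$. Let $t\in T$ be a closed point with fiber
$X_t$. Then
$$
\bigl(R^if_*\o_X(D)\bigr)_t=0\qtq{for} i>\max\{0,\dim (Z\cap X_t)\}.
$$
\end{thm}

\begin{say}[Applications and examples]\label{appl.say}
Write $c=c(n)$.

(\ref{appl.say}.1) Let $(X,\Delta)$ be projective and $F$-pure with
$-(K_X+\Delta)$ nef. This covers Fano and Calabi--Yau pairs. Then every ample
Cartier divisor $H$ is allowed in (\ref{main.thm}). Thus, for $m\geq c$, the
divisor $mH$ is very ample and
$$
H^i\bigl(X,\o_X(mH)\bigr)=0\qtq{for} i>0.
$$

(\ref{appl.say}.2) Let $(X,\Delta)$ be projective and $F$-pure, with
$H:=r(K_X+\Delta)$ ample and Cartier for some integer $r>0$. Assume that the
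coefficients of $\Delta$ are 1 or of the form $1-\frac1j$. As in
\cite[4.4]{k-loc}, the fractional part of $m\Delta$ is then at most $\Delta$,
and
$$
mK_X+\rdown{m\Delta}=K_X+\bigl(\Delta-\{m\Delta\}\bigr)+(m-1)(K_X+\Delta).
$$
Therefore
$$
h^0\bigl(X,\o_X(mK_X+\rdown{m\Delta})\bigr)=
\chi\bigl(X,\o_X(mK_X+\rdown{m\Delta})\bigr)\qtq{for} m>cr.
$$
So these plurigenera are locally constant in any projective family of such
pairs in which the sheaves $\o(mK+\rdown{m\Delta})$ form a flat family. For
instance, in a smooth family of canonically polarized $n$-folds over a
connected Noetherian base, possibly of mixed characteristic, the $m$th
plurigenus is constant for every $m>c$.

(\ref{appl.say}.3) Let $X$ be a normal, projective, $\q$-Gorenstein variety
with isolated singularities and $\Delta=0$. By (\ref{general.thm}), the
vanishing (\ref{main.thm}.1) holds however bad the singular points are. It
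also holds for klt threefolds if $p>5$, since these are $F$-pure in
codimension 2 \cite{st}.

(\ref{appl.say}.4) Let $x\in X$ be the only singular point of a normal affine
$n$-fold and $g:Y\to X$ a resolution that is an isomorphism over
$X\setminus\{x\}$. Let $E$ be an effective divisor supported on
$W:=g^{-1}(x)$ such that $-E$ is $g$-ample and $-E-K_Y$ is $g$-nef. Then
$$
g_*\o_Y\bigl(-(2c+1)E\bigr)\cdot H^i_x(X,\o_X)=0\qtq{for} i<n.
$$
Indeed, by (\ref{main.thm}), the sheaves $\omega_Y(-cE)$ and $\o_Y(-(c+1)E)$
have no higher cohomology. By duality, the first of these gives that
$H^i_W\bigl(Y,\o_Y(cE)\bigr)=0$ for $i<n$; cf.\ \cite[Prop.19]{k-loc}. So, for
$2\leq i<n$, every class in $H^i_x(X,\o_X)=H^{i-1}(Y\setminus W,\o_Y)$ comes
from $H^{i-1}\bigl(Y,\o_Y(cE)\bigr)$. Multiplying by a section of
$\o_Y(-(2c+1)E)$ moves it to $H^{i-1}\bigl(Y,\o_Y(-(c+1)E)\bigr)=0$.

(\ref{appl.say}.5) The ampleness of $A$ is not enough in (\ref{main.thm}.1),
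since there are smooth Fano varieties with an ample divisor $L$ such that
$H^1(X,\o_X(L))\neq 0$ \cite{tot}. Nor can we omit the nefness of
$H-(K_X+\Delta)$ from (\ref{main.thm}). By \cite{gzz}, for every $m$ there is
a smooth surface with an ample divisor $H$ such that $K_X+mH$ has base points.
\end{say}

The proof has two parts. The first deduces vanishing from the existence of
enough local Frobenius splittings with bounded poles. The second constructs
such splittings.

\begin{say}[The method of local splittings]\label{method.say}
From now on $T$ is affine, $t\in T$ is a closed point, and ample or nef means
$f$-ample or $f$-nef. We use two standard facts. First, for $\z$-divisors
$B,D$, duality for the finite map $F^e$ gives that
$$
\shom\bigl(F^e_*\o_X(B),\o_X(D)\bigr)\cong
F^e_*\o_X\bigl((1-q)K_X+qD-B\bigr).
\eqno{(\ref{method.say}.1)}
$$
Both sides are $S_2$, so this can be checked where $K_X,B,D$ are Cartier.
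Multiplying a section on the right by a function $r$ replaces the
corresponding map $\phi$ by $\phi(r\,\cdot)$. Second, if $P$ is an ample
$\q$-Cartier $\q$-divisor then, for $j\gg 1$,
$$
\o_X\bigl(B+\rdown{jP}\bigr)\mbox{ and }\o_X\bigl(B+\rup{jP}\bigr)
\mbox{ are globally generated and acyclic.}
\eqno{(\ref{method.say}.2)}
$$
Indeed, these are twists of finitely many coherent sheaves by large powers of
an ample line bundle.

If $X$ is globally $F$-split, one proves vanishing by exhibiting a sheaf
$\cG$ as a direct summand of an acyclic sheaf $\cF$. If $X$ is only $F$-pure,
then $\cG$ is a summand only locally, and the local splittings have poles.
The key point is that the kernel of $\cF\to\cG$ is again locally a summand,
with the same poles, so the process can be repeated. Similar uses of
annihilators of extensions appear in the study of generation in module
categories \cite{it}.
\end{say}

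\begin{claim}\label{syz.claim}
Let $N$ be a Cartier divisor on $X$, $s_1,\dots,s_r$ sections of $\o_X(N)$
and $u:\cF\to\cG$ a map of coherent sheaves. Assume that, for some $i>0$,
\begin{enumerate}
\item each multiplication map $s_j:\cG(-N)\to \cG$ factors through $u$,
\item $R^{i+m}f_*\bigl(\cF(-mN)\bigr)=0$ for $0\leq m\leq n-i$ and
\item $X_t\cap(s_1=\cdots=s_r=0)$ has dimension $<i$.
\end{enumerate}
Then $(R^if_*\cG)_t=0$.
\end{claim}

Proof. We use descending induction on $i$, the case $i>n$ being clear.
Choose $v_j:\cG(-N)\to\cF$ with $uv_j=s_j$ and set $\cG_1:=\ker u$. The map
$$
\rho_j:=s_j-v_ju:\ \cF(-N)\to\cF
$$
satisfies $u\rho_j=0$, so its image lies in $\cG_1$. On the subsheaf
$\cG_1(-N)$ it is multiplication by $s_j$. Therefore
$$
u_1:=(\rho_1,\dots,\rho_r):\ \cF(-N)^{\oplus r}\to\cG_1
$$
satisfies (1--3) with $i+1$ in place of $i$, and so
$(R^{i+1}f_*\cG_1)_t=0$. Since $R^if_*\cF=0$, we get that
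$(R^if_*\im u)_t=0$. The cokernel of $u$ is killed by every $s_j$. By (3) and
the theorem on formal functions, its $R^if_*$ also vanishes at $t$. \qed

\begin{defn}\label{S.defn}
For a Cartier divisor $N$ set
$$
S_e(N):=\bigl\{\phi(1)\ :\
\phi\in\operatorname{Hom}\bigl(F^e_*\o_X(\Delta_e),\o_X(N)\bigr)\bigr\}
\subset H^0\bigl(X,\o_X(N)\bigr).
$$
This is a variant of the linear systems of \cite{sch-can}. By
(\ref{pair.defn}.1), $S_{e+1}(N)\subset S_e(N)$. The images of these modules
in the finite dimensional space $H^0\bigl(X_t,\o_{X_t}(N)\bigr)$ thus
stabilize. So the common zero set of $S_e(N)$ on $X_t$ is independent of
$e\gg 1$; denote it by $B(N)$. If $s\in S_e(N)$ then $s^j\in S_e(jN)$, hence
$$
B(jN)\subset B(N)\qtq{for} j\geq 1.
\eqno{(\ref{S.defn}.1)}
$$
\end{defn}

\begin{cor}\label{van.cor}
Let $D$ be a $\z$-divisor and $0\leq\Delta'\leq\Delta$ such that
$A:=D-K_X-\Delta'$ is $\q$-Cartier. Let $i>\max\{0,\dim B(N)\}$ and assume
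that $A-mN$ is ample for $0\leq m\leq n-i$. Then
$\bigl(R^if_*\o_X(D)\bigr)_t=0$.
\end{cor}

Proof. Take $e\gg 1$ and let $s_j=\phi_j(1)$ be generators of $S_e(N)$. We
apply (\ref{syz.claim}) to $\cG:=\o_X(D)$ and
$$
\cF:=\shom\bigl(F^e_*\o_X(\rdown{(q-1)\Delta'}),\o_X(D)\bigr),
$$
where $u$ is evaluation at 1. By (\ref{pair.defn}.1), we can restrict each
$\phi_j$ to $F^e_*\o_X(\rdown{(q-1)\Delta'})$. A local section of $\cG(-N)$
is a map $g:\o_X(N)\to\o_X(D)$, and $v_j(g):=g\circ\phi_j$ gives the
factorization (\ref{syz.claim}.1). By (\ref{method.say}.1),
$$
\cF(-mN)\cong F^e_*\o_X\bigl(D-mN+\rup{(q-1)(A-mN)}\bigr),
$$
so (\ref{syz.claim}.2) follows from (\ref{method.say}.2). Finally
(\ref{syz.claim}.3) holds by assumption. \qed

\begin{say}[A special case]\label{special.say}
Assume that $(X,\Delta)$ is $F$-pure and $H$ is ample and base point free.
Let $N$ be a Cartier divisor such that $N-(K_X+\Delta)-nH$ is ample. The
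argument of \cite{kee, sch-can} shows that $B(N)=\emptyset$. Indeed, by
(\ref{method.say}.1--2), the sheaf
$$
\shom\bigl(F^e_*\o_X(\Delta_e),\o_X(N)\bigr)\cong
F^e_*\o_X\bigl(K_X+\red\Delta+\rdown{q(N-K_X-\Delta)}\bigr)
$$
is 0-regular with respect to $H$ for $e\gg1$, hence globally generated. By
$F$-purity, evaluation at 1 maps it onto $\o_X(N)$.

Thus (\ref{van.cor}) applies for every $i>0$. If $H-(K_X+\Delta)$ is nef, we
can take $N=(n+2)H$. If $X$ is smooth and projective and $\Delta=0$, we can
take $N=K_X+(n+1)H$, and we obtain that
$$
H^i\bigl(X,\o_X(nK_X+n^2H+P)\bigr)=0\qtq{for} i>0,
$$
for every ample, base point free $H$ and every nef divisor $P$. \qed
\end{say}

In general we cut down $B(N)$ one dimension at a time, as in the
characteristic 0 proofs of effective base point freeness \cite{k-eff, dem}.
Those proofs obtain sections from vanishing theorems. We obtain them from
Seshadri constants instead.

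\begin{defn}\label{aux.defn}
Let $X$ be reduced and projective over $T$, and let $L$ be an ample Cartier
divisor on $X$.
\begin{enumerate}
\item For a closed point $x\in X$, the {\it Seshadri constant}
$\epsilon(L,x)$ is the infimum of $(L\cdot C)/\mult_xC$ over all proper,
integral curves $C\ni x$. It is $\infty$ if there are no such curves.
\item $X$ is {\it $L$-split} at a (not necessarily closed) point $x$ if, for
every $e\gg1$, there is a global map $F^e_*\o_X(-qL)\to\o_X$ that is
surjective at $x$.
\item Let $V$ be a projective variety with normalization $\bar V$ and $M$ a
$\q$-Cartier $\q$-divisor on $V$. We write $K_V\preceq M$ if
$M|_{\bar V}-K_{\bar V}$ is $\q$-linearly equivalent to an effective
$\q$-divisor. Here $K_{\bar V}$ need not be $\q$-Cartier.
\end{enumerate}
We also fix the constants
$$
\lambda:=2(n+3)^3\qtq{and} \theta:=(n+3)\lambda^n.
$$
\end{defn}

The next proof relies on (\ref{jets.lem}), (\ref{subadj.lem}) and
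(\ref{generic.prop}), which are established afterwards.

\begin{prop}\label{free.prop}
Let $(X,\Delta)$ be a pair of dimension $n$, projective over $T$ and $F$-pure
outside a closed subset $Z$. Let $H$ be an ample Cartier divisor such that
$H-(K_X+\Delta)$ is ample. Then $B(\theta^{n+1}H)\subset Z$.
\end{prop}

Proof. By (\ref{method.say}.1), maps $F^e_*\o_X(\Delta_e-qH)\to\o_X$
correspond to sections of
$$
\o_X\bigl(K_X+\red\Delta+\rdown{q(H-K_X-\Delta)}\bigr),
$$
and this sheaf is globally generated for $e\gg1$. Let $x\notin Z$ be any
point and trivialize $H$ near $x$. A local splitting at $x$ can then be
written as $\sum\phi_l(r_l\,\cdot)$, with global maps $\phi_l$ and
$r_l\in\o_{X,x}$. Evaluating at 1 shows that there are
$$
\phi:F^e_*\o_X(\Delta_e-qH)\to\o_X\ \mbox{ and }\ r\in\o_{X,x}
\ \mbox{ such that $\phi(r)$ is a unit.}
\eqno{(\ref{free.prop}.1)}
$$
In particular, $X$ is $H$-split at every point outside $Z$.

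Set $m_j:=\theta^j$, $B_0:=X_t$ and $B_j:=B(m_jH)$ for $j\geq 1$. By
(\ref{S.defn}.1), $B_{j+1}\subset B_j$. Let $V$ be an irreducible component
of $B_j$ that is not contained in $Z$. We show that $V\not\subset B_{j+1}$.
This implies that $\dim(B_j\setminus Z)\leq n-j$, hence $B_{n+1}\subset Z$.

The set $B_j$ is cut out by functions from the maximal ideal of $t$, together
with sections of $\o_X(m_jH)$ if $j\geq 1$. Thus (\ref{subadj.lem}), with
$a=\mu=1$ and $b=m_j$, gives that
$$
K_V\preceq (n+2)m_jH.
$$
By (\ref{generic.prop}), there is a closed point $x\in V\setminus Z$, lying
on no other irreducible component of $B_j$, such that
$$
(H\cdot C)\geq \frac{n+1}{(n+2)\lambda^nm_j}\,\mult_xC
\eqno{(\ref{free.prop}.2)}
$$
for every curve $x\in C\subset V$. (If $V$ is a point, there is nothing to
check.) Any other proper curve $C\ni x$ lies in $X_t$ but not in $B_j$. Then
some section of $\o_X(m_jH)$ vanishes at $x$ but not on $C$, so
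$m_j(H\cdot C)\geq\mult_xC$, and (\ref{free.prop}.2) holds again. Therefore
$$
(m_{j+1}-1)\,\epsilon(H,x)\geq n+1.
$$
Take $e\gg1$ and $\phi,r$ as in (\ref{free.prop}.1). By (\ref{jets.lem}.1),
there is a section $g$ of $\o_X\bigl((m_{j+1}-1)qH\bigr)$ that is congruent
to $r$ modulo $\fm_x^{[q]}$. Then
$$
\phi(g\,\cdot):F^e_*\o_X(\Delta_e)\to\o_X(m_{j+1}H)
$$
sends 1 to $\phi(g)$, which is congruent to the unit $\phi(r)$ modulo
$\fm_x$. Thus $x\notin B_{j+1}$. \qed

\begin{say}[Proof of Theorems \ref{main.thm} and \ref{general.thm}]
We may assume that $T$ is affine and $A=D-K_X-\Delta'$. Since
$2H-(K_X+\Delta)$ is ample, (\ref{free.prop}) shows that
$$
B(N)\subset Z\cap X_t\qtq{for} N:=2\theta^{n+1}H.
$$
From $\theta\leq (n+3)^{4n+1}$ we get that
$$
2(n+1)\theta^{n+1}\leq (n+3)^{2+(4n+1)(n+1)}<c(n).
$$
So $A-mN$ is ample for $0\leq m\leq n+1$. Now (\ref{van.cor}) gives
(\ref{general.thm}), hence also (\ref{main.thm}.1).

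Assume next that $Z=\emptyset$. After shrinking $T$ around $t$, the ample
divisor $N$ is base point free. We can also apply (\ref{van.cor}), in degree
$i$, to $D-iN$ and to $D-(i+1)N$. After shrinking $T$ again, $\o_X(D)$ and
$\o_X(D-N)$ are thus 0-regular with respect to $N$. By the
Castelnuovo--Mumford lemma they are globally generated, which proves
(\ref{main.thm}.2), and the maps
$$
H^0\bigl(X,\o_X(D-N)\bigr)\otimes H^0\bigl(X,\o_X(N)\bigr)^{\otimes j}\to
H^0\bigl(X,\o_X(D+(j-1)N)\bigr)
$$
are surjective. If $D$ is Cartier, then $D+(j-1)N$ is very ample for $j\gg1$.
Therefore $|D-N|$ and $|N|$ together embed $X$ into a product of two
projective spaces over $T$. Composing with the Segre embedding gives
(\ref{main.thm}.3). \qed
\end{say}

\subsection*{Conditions for separating jets}{\ }

Let $(R,\fp)$ be a local ring of dimension $\leq n$ with infinite residue
field. Then $\fp$ has a reduction $J$ generated by $n$ elements, and
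$J^{nq}\subset J^{[q]}$. So there is a $\rho\geq 0$ such that
$$
\fp^{nq+\rho}\subset\fp^{[q]}\qtq{for every} q.
\eqno{(*)}
$$
Combining Seshadri constants with Frobenius powers in the following way is an
idea of \cite{ms}.

\begin{lem}\label{jets.lem}
Let $X$ be reduced, projective over $T$ and of dimension $\leq n$. Let $L$ be
an ample Cartier divisor and $x\in X$ a closed point. Then, for $e\gg1$, the
restriction map $H^0\bigl(X,\o_X(qL)\bigr)\to\o_{X,x}/I$ is surjective in the
following cases.
\begin{enumerate}
\item $\epsilon(L,x)>n$ and $I=\fm_x^{[q]}$.
\item $\epsilon(L,x)>n+1$, $X$ is smooth at $x$ and $I=(\fm_x^2)^{[q]}$.
\end{enumerate}
\end{lem}

Proof. Choose a rational number $\tau<\epsilon(L,x)$ such that $\tau>n$ in
case (1) and $\tau>n+1$ in case (2). Then $\fm_x^{\rup{q\tau}}\subset I$ for
$e\gg1$. In case (1) this follows from $(*)$. In case (2), a monomial of
degree $\geq(n+1)q$ in at most $n$ variables is divisible by the $q$th power
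of a quadratic monomial.

Let $\pi:Y\to X$ be the blow-up of $\fm_x$, with exceptional Cartier divisor
$E$. If $C'$ is the strict transform of a proper curve $C$ then
$(E\cdot C')=\mult_xC$. So $\pi^*L-\tau'E$ is nef for
$0\leq\tau'<\epsilon(L,x)$, and it is ample for small $\tau'>0$. Hence
$\pi^*L-\tau E$ is ample. Since $R\pi_*\o_Y(-jE)=\fm_x^j$ for $j\gg1$, Serre
vanishing on $Y$ gives that
$H^1\bigl(X,\fm_x^{\rup{q\tau}}\otimes\o_X(qL)\bigr)=0$ for $e\gg1$. \qed

\subsection*{Conditions for bounding canonical divisors}{\ }

The next two lemmas pass between (\ref{aux.defn}.2) and (\ref{aux.defn}.3).

\begin{lem}\label{open.lem}
Let $V$ be a normal projective variety, $L$ an ample Cartier divisor and
$\kappa$ a positive integer such that $K_V\preceq\kappa L$. Then $V$ is
$(\kappa+1)L$-split at every point of a dense open subset.
\end{lem}

Proof. Choose $r>0$ and an effective $\z$-divisor $G\sim r(\kappa L-K_V)$.
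Write $q-1=jr+j'$ with $0\leq j'<r$. Then
$$
(1-q)K_V+(\kappa+1)qL\sim jG+(lL-j'K_V)\qtq{for some} l\geq q,
$$
and $\o_V(lL-j'K_V)$ is globally generated for $e\gg1$. So the left hand side
has no base points on $V\setminus(\sing V\cup\supp G)$. Under
(\ref{method.say}.1), a section that does not vanish at a smooth point
corresponds to a map that is surjective there. \qed
\medskip

The converse direction is an asymptotic form of $F$-adjunction
\cite{sch-adj}.

\begin{lem}\label{subadj.lem}
Let $X$ be reduced, projective over $T$ and of dimension $\leq n$. Let $H$ be
an ample Cartier divisor and $V\subset X$ a projective subvariety. Let
$(R,\fp)$ be the local ring of $X$ at the generic point of $V$. Assume that,
for some positive integers $a,b,\mu$,
\begin{enumerate}
\item $X$ is $aH$-split at the generic point of $V$ and
\item there are sections $w_l\in H^0\bigl(X,\o_X(b_lH)\bigr)$, with
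$0\leq b_l\leq b$, that generate a $\fp$-primary ideal
$\fb\subset\fp^{\mu}$ of $R$.
\end{enumerate}
Then $K_V\preceq\tau H$ for every rational number $\tau>a+nb/\mu$.
\end{lem}

Proof. Trivialize $H$ over $\spec R$. Fix $\ell>0$ with
$\fp^\ell\subset\fb$, and $b'>0$ such that $I_V\otimes\o_X(b'H)$ is globally
generated. For $e\gg1$, let $\phi:F^e_*\o_X(-aqH)\to\o_X$ be a map given by
(1) and set
$$
I:=\{g\in R:\phi(gR)\subset\fp\}.
$$
This is a proper ideal and it contains $\fp^{[q]}$. Let $\nu\geq 0$ be the
largest integer with $\fb^\nu\not\subset I$. By $(*)$, $\nu\mu<nq+\rho$.

Choose a product $g$ of $\nu$ of the $w_l$ such that $g\notin I$. Then
$g\fp^\ell\subset I$. Let $j<\ell$ be the largest integer with
$g\fp^j\not\subset I$, and choose a product $h$ of $j$ global sections of
$I_V\otimes\o_X(b'H)$ such that $gh\notin I$. Since $gh\fp\subset I$, the map
$\phi(gh\,\cdot)$ sends $I_V$ into $I_V$ at the generic point of $V$, hence
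everywhere. So it induces a map
$$
\psi:F^e_*\o_V(-m'H)\to\o_V\qtq{where} m'\leq aq+\nu b+\ell b',
$$
and $\psi\neq 0$ since $gh\notin I$.

For some $b''$, independent of $e$, a nonzero section of the conductor
twisted by $b''H$ gives an injection $\o_{\bar V}(-b''H)\to\o_V$. Composing
with $\psi$ we get a nonzero map
$$
F^e_*\o_{\bar V}\bigl(-(m'+b'')H\bigr)\to\o_V\subset\o_{\bar V}.
$$
It is linear over the function field, hence over $\o_{\bar V}$. By
(\ref{method.say}.1), $(1-q)K_{\bar V}+(m'+b'')H$ is linearly equivalent to
an effective divisor. It remains to note that $(m'+b'')/(q-1)<\tau$ for
$e\gg1$. \qed

\subsection*{Conditions for bounding Seshadri constants}{\ }

In characteristic 0, Seshadri constants at very general points are bounded
from below in \cite{ekl} by differentiating a family of sections in the
direction of the parameters. That argument needs generic smoothness. We
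differentiate on the variety itself instead, and the resulting poles are
controlled by the canonical divisor. The local computation is the usual
Newton iteration, as in Eisenstein's theorem on algebraic power series.

Let $L$ be a Cartier divisor on a projective variety $V$ of dimension $d$.
We say that $L$ {\it gives coordinates} if there are sections
$t_0,\dots,t_d$ of $\o_V(L)$ such that $t_1/t_0,\dots,t_d/t_0$ is a
separating transcendence basis of $k(V)$.

\begin{lem}\label{diff.lem}
Let $V$ be a normal projective variety of dimension $d$ and $L$ an ample
Cartier divisor that gives coordinates. Assume that $K_V\preceq\kappa L$ and
let $\gamma\geq 2(\kappa+d+1)$ be an integer. Then there are a smooth, dense,
open $U\subset V$ and an integer $r>0$ with the following property.

For every nonzero $s\in H^0\bigl(V,\o_V(mL)\bigr)$ and every positive multiple
$j$ of $r$, there is a subspace
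$W_j(s)\subset H^0\bigl(V,\o_V((m+\gamma j)L)\bigr)$ such that, for all closed
points $y\in U$,
\begin{enumerate}
\item $y$ is a base point of $W_j(s)$ iff $\mult_ys>j$ and
\item every member of $W_j(s)$ has multiplicity $\geq\mult_ys-j$ at $y$.
\end{enumerate}
\end{lem}

Proof. Let $V^0$ be the smooth locus of $V$ and
$\hat V:=\spec_{V^0}\bigoplus_{m\in\z}\o_{V^0}(mL)$. Since $V$ is normal,
sections of $\o_V(mL)$ are the same as regular functions on $\hat V$ that are
homogeneous of degree $m$. The functions $\mathbf t=(t_0,\dots,t_d)$ form a
separating transcendence basis of $K:=k(\hat V)$. So there is a unique
$k$-algebra map
$$
K\to K[[z_0,\dots,z_d]],\qquad
g\mapsto \textstyle\sum_\alpha(\partial_\alpha g)\,z^\alpha,
$$
that is the identity modulo $(z)$ and sends $t_l$ to $t_l+z_l$. By uniqueness,
the Hasse derivative $\partial_\alpha$ lowers degrees by $|\alpha|$. The
divisor of $dt_0\wedge\cdots\wedge dt_d$ is the pull-back of an effective
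divisor $J\sim K_V+(d+1)L$ on $V$.

We claim that if $g$ is regular on $\hat V$, then the poles of
$\partial_\alpha g$ are at most $2|\alpha|J$. Let $\o$ be the local ring of a
closed point of $\hat V$, with coordinates $\mathbf y$. Let
$M:=\partial\mathbf t/\partial\mathbf y$, with determinant $\delta$ and
adjugate $M^*$. For new variables $\mathbf u$, Taylor expansion gives that
$$
\mathbf t(\mathbf y+\delta\mathbf u)=
\mathbf t+\delta M\mathbf u+\delta^2Q(\mathbf u),
$$
where the entries of $Q$ lie in $(\mathbf u)^2\o[[\mathbf u]]$. The equation
$\mathbf u+M^*Q(\mathbf u)=M^*z$ has a solution $\mathbf u(z)$ with entries in
$(z)\o[[z]]$. Multiplying it by $\delta M$ shows that
$\mathbf t\bigl(\mathbf y+\delta\mathbf u(z)\bigr)=\mathbf t+\delta^2z$. Since
$K/k(\mathbf t)$ is separable, this implies that
$$
\textstyle\sum_\alpha\delta^{2|\alpha|}(\partial_\alpha g)\,z^\alpha=
g\bigl(\mathbf y+\delta\mathbf u(z)\bigr)\in\o[[z]],
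$$
proving the claim.

By the choice of $\gamma$, there are $r>0$ and a nonzero section $w$ of
$\o_V(r\gamma L)$ whose divisor is at least $2rJ$. Let $W_j(s)$ be the span of
$$
w^{j/r}\,t_0^{|\alpha|}\,\partial_\alpha s\qtq{for} |\alpha|\leq j.
$$
These are regular and homogeneous of degree $m+\gamma j$. Set
$U:=V^0\cap(wt_0\neq0)$. Over $U$, the $t_l$ are \'etale coordinates on
$\hat V$ and the $\partial_\alpha s$ are the Taylor coefficients of $s$. This
gives (1) and (2). \qed
\medskip

Next we look for a jump in the multiplicity of a very singular section, a
device also used in \cite{ekl}. Set
$$
\sigma:=n+5,\qquad \gamma:=2n(n+2)\qtq{and} \kappa_d:=1+(n-d)(n+2).
$$
Then $\lambda\geq 1+\sigma(1+\gamma)$, and $\gamma\geq2(\kappa_d+d+1)$ for
$1\leq d\leq n$.

\begin{lem}\label{cut.lem}
Let $V$ be a normal projective variety of dimension $1\leq d\leq n$ and $L$ an
ample Cartier divisor. Assume that
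\begin{enumerate}
\item $K_V\preceq\kappa_dL$,
\item $L$ gives coordinates and
\item $\epsilon(L,y)<\sigma$ for every closed point $y$ of a dense open
subset.
\end{enumerate}
Then there is a subvariety $V'\subset V$ of some dimension $d'\geq1$ such that
$(L^{d'}\cdot V')\leq\lambda^{nd'}$.
\end{lem}

Proof. We use induction on $d$. If $(L^d)\leq\lambda^{nd}$ we take $V'=V$, so
assume that $(L^d)>\lambda^{nd}$. Take $U$ and $r$ from (\ref{diff.lem}). By
(3) and (\ref{open.lem}), we can shrink $U$ so that $V$ is
$(\kappa_d+1)L$-split at every point of $U$ and every closed point $y\in U$
lies on a curve $C_y$ with
$$
(L\cdot C_y)<\sigma\mult_yC_y.
$$
Pick a closed point $x\in U$. Counting conditions shows that, for a large
multiple $m$ of $r$, there is a nonzero section $s$ of $\o_V(mL)$ with
$\mult_xs>m\lambda^n$. For $0\leq i\leq d$ set
$$
j_i:=m\lambda^i\qtq{and} Z_i:=\{y\in U:\mult_ys>j_i\}.
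$$
These sets are closed in $U$, and
$x\in Z_d\subset\cdots\subset Z_0\neq U$. Choose an increasing chain of
irreducible components, one from each $Z_i$. It has $d+1$ members, with
dimensions between $0$ and $d-1$. So, for some $i$, the sets $Z_i$ and
$Z_{i+1}$ have a common irreducible component. Let $V_1\subsetneq V$ be its
closure. Set
$$
W:=W_{j_i}(s),\qquad b:=m+\gamma j_i\qtq{and} \mu:=(\lambda-1)j_i.
$$
Then $\mu\geq\sigma b$. By (\ref{diff.lem}), $W$ consists of sections of
$\o_V(bL)$, its base locus on $U$ is $Z_i$, and its members have multiplicity
$\geq\mu$ at every closed point $y\in V_1\cap U$.

For such a point, $b(L\cdot C_y)<\mu\mult_yC_y$, so every member of $W$
vanishes on $C_y$. Thus $C_y\cap U\subset Z_i$. If $y$ lies on no other
irreducible component of $Z_i$, then $C_y\subset V_1$. Hence
$d_1:=\dim V_1\geq1$, and (3) holds on the normalization $\bar V_1$.

The $t_l/t_0$ are \'etale coordinates on $U$, so their differentials span
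$\Omega_{k(V_1)/k}$. Thus (2) holds on $\bar V_1$.

The order of vanishing of a section along $V_1$ equals its multiplicity at a
general closed point of $V_1$. So (\ref{subadj.lem}) applies to $V_1\subset V$
and $W$, with $a=\kappa_d+1$ and $b/\mu\leq 1$. It gives that
$K_{V_1}\preceq(\kappa_d+n+2)L$. Since $\kappa_d+n+2\leq\kappa_{d_1}$,
condition (1) also holds on $\bar V_1$.

By induction, $\bar V_1$ contains a subvariety with the required degree bound,
and we let $V'$ be its image in $V$. (For $d=1$ the inequalities
$1\leq d_1<d$ are impossible, so the first case always occurs.) \qed

\begin{prop}\label{generic.prop}
Let $V$ be a projective variety of dimension $1\leq d\leq n$ and $H$ an ample
Cartier divisor such that $K_V\preceq H$. Then the closed points $x\in V$ with
$$
\epsilon(H,x)>(n+1)\lambda^{-n}
$$
are Zariski dense.
\end{prop}

Proof. We may assume that $V$ is normal. Let $\epsilon_0$ be the supremum of
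those $\tau$ for which the set $\{x:\epsilon(H,x)>\tau\}$ is dense. It is
positive, since a multiple of $H$ is very ample. We need to show that
$\epsilon_0>(n+1)\lambda^{-n}$, so we may assume that $\epsilon_0\leq1$. Let
$m$ be the smallest integer such that
$$
(m-2)\epsilon_0>n+1.
\eqno{(\ref{generic.prop}.1)}
$$
We check the assumptions of (\ref{cut.lem}) for $L:=mH$. The first is clear,
and the third holds since $m\epsilon_0\leq n+4<\sigma$.

By (\ref{open.lem}) and (\ref{generic.prop}.1), there is a smooth closed point
$x$ such that $V$ is $2H$-split at $x$ and
$\epsilon\bigl((m-2)H,x\bigr)>n+1$. So, for $e\gg1$, there is a map
$$
F^e_*\o_V\bigl((m-2)qH\bigr)\to\o_V(L)
$$
that is surjective at $x$. It sends $(\fm_x^2)^{[q]}$ into $\fm_x^2$. Thus, by
(\ref{jets.lem}.2), $H^0\bigl(V,\o_V(L)\bigr)$ maps onto $\o_{V,x}/\fm_x^2$,
and so $L$ gives coordinates.

Let $V'$ be the subvariety given by (\ref{cut.lem}). Since $H$ is ample and
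Cartier,
$$
m^{d'}\leq m^{d'}(H^{d'}\cdot V')=(L^{d'}\cdot V')\leq\lambda^{nd'}.
$$
Hence $m\leq\lambda^n$, and (\ref{generic.prop}.1) gives that
$\epsilon_0>(n+1)\lambda^{-n}$. \qed

\end{document}
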